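\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[totalwidth=480pt,totalheight=680pt]{geometry}
\theoremstyle{remark}
\newtheorem{assumptions}{Assumptions}[section]
\newtheorem{remark}[assumptions]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[assumptions]{Theorem}
\newtheorem{lemma}[assumptions]{Lemma}
\newtheorem{corollary}[assumptions]{Corollary}
\addtokomafont{disposition}{\normalfont\scshape}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\par\medskip\noindent\fbox{\textsf{Step #1.}}\ }

\begin{document}

\title{\LARGE The Shannon theorem for singular random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

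\begin{abstract}\small\noindent\textsc{Abstract.}
The entropy theory of random walks on locally compact groups has relied on densities with respect to Haar measure. We remove this restriction. For every step distribution $\mu$ with finite first moment, however singular, the $\mu^{*n}$-mass of a fixed neighborhood of the position at time $n$ decays almost surely at a deterministic exponential rate. The same holds, conditionally on the past, for stationary ergodic steps. Subadditivity fails in this setting. We show instead that each increment of the information process is the difference of two log-likelihood ratios, and that both ratios are backwards martingales. We relate the resulting entropy to Furstenberg entropy and to bounded harmonic functions. As an application, the Furstenberg measure on Oseledets flags is exact dimensional for every law on $\mathrm{GL}_d(\R)$ with finite first moment. Ledrappier and Lessa had obtained this for discrete laws.

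\bigskip\noindent\textit{MSC 2020 subject classifications:} Primary 60B15, 28D20; secondary 60G42, 37C45, 37H15

\bigskip\noindent\textit{Keywords and phrases:} Asymptotic entropy, Shannon--McMillan--Breiman theorem, locally compact groups, singular measures, time reversal, exact dimension
\end{abstract}

\tableofcontents

\section{Introduction}

We establish an almost sure Shannon--McMillan--Breiman theorem for random walks on locally compact groups, with no regularity imposed on the law of the steps. This law may sit on finitely many generators of a dense subgroup, or on a fractal set. The steps need not even be independent.

Let $G$ be a locally compact, second countable group with identity $e$, left Haar measure $m$, and modular function $\Delta$ given by $m(Ag)=\Delta(g)\,m(A)$. Consider the products
\begin{equation}
X_0=e,\qquad X_n=g_1g_2\cdots g_n,
\end{equation}
at first with independent steps of common law $\mu$. If $G$ is countable and $\mu$ has finite entropy, Derriennic \cite{Der80} and Kaimanovich and Vershik \cite{KV83} showed by subadditivity that
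\begin{equation}\label{discrete}
-\tfrac1n\log\mu^{*n}(\{X_n\})\longrightarrow h\qquad\text{almost surely},
\end{equation}
where $h$ is the asymptotic entropy of Avez \cite{Ave72}. For absolutely continuous $\mu$ there is a parallel theory of differential entropy \cite{Der86}. Derriennic asked for an analogue of \eqref{discrete} on locally compact groups, and Forghani and Tiozzo \cite{FT22} obtained a weak form of it for bounded densities with finite first moment.

When all the powers $\mu^{*n}$ are singular, there is no density to work with. What remains meaningful is the mass near $X_n$. Call a relatively compact Borel neighborhood $K$ of $e$ a \textit{window}. The problem is then whether
\begin{equation}\label{problem}
-\tfrac1n\log\mu^{*n}(X_nK)
\end{equation}
converges. To our knowledge this has been open for general $G$, even in expectation and even for finitely supported $\mu$.

The difficulty is that $xK\cdot yK$ can be far larger than $xyK$, so subadditivity is lost. For example, let $\mu$ be uniform on the two affine maps $x\mapsto x/2\pm\varepsilon$ of the line, and let $K=\{x\mapsto ax+b\colon |\log a|\leqslant1,\ |b|\leqslant1\}$. Then $-\log\mu^{*n}(X_nK)$ vanishes as long as $2^{n+2}\varepsilon\leqslant1$, yet it grows like $n\log2$. For particular groups, the behavior of \eqref{problem} is closely tied to the dimension theory of stationary measures. We refer to Feng and Hu \cite{FH09} for similarities, to Hochman and Solomyak \cite{HS17} for $\mathrm{SL}_2(\R)$, and to Rapaport \cite{Rap21} and Ledrappier and Lessa \cite{LL23} for higher rank. These works use the geometry of a known boundary, which a general group does not provide.

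We shall solve the problem under the following conditions.

\begin{assumptions}\label{ass}\
\begin{enumerate}[label=(\roman*)]
\item The map $\theta$ is an invertible, ergodic, measure-preserving transformation of a probability space $(\Omega,\mathcal A,\PP)$. The $\sigma$-algebras $\F(k)=\theta^{-k}\F(0)$ increase with $k\in\mathbb Z$. The steps are $g_k=g_0\circ\theta^k$, where $g_0\colon\Omega\to G$ is $\F(0)$-measurable.
\item There are a compact symmetric neighborhood $U$ of $e$ and a Borel function $\kappa\colon G\to[0,\infty)$ such that $\kappa(x^{-1})=\kappa(x)$ for all $x$, and
\begin{equation}\label{moment}
\int_G \mathrm e^{-\kappa}\dd m<\infty,\qquad
\E\int_U\int_U\kappa(v^{-1}g_1v')\dd m(v)\dd m(v')<\infty.
\end{equation}
\end{enumerate}
\end{assumptions}

We speak of the \textit{random walk case} when the $g_k$ are independent with law $\mu$ and $\F(0)=\sigma(g_k\colon k\leqslant0)$.

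\begin{remark}\label{first}
Suppose that $U$ generates $G$, with word length $|\cdot|$, and that $\E|g_1|<\infty$. Finitely many left translates of $U$ cover $U^2$, so $m(U^k)$ grows at most exponentially. Hence (ii) holds with $\kappa$ a large multiple of $|\cdot|$.

Condition (ii) also holds if $G$ is countable and the law $\mu$ of $g_1$ has finite entropy. Take $U=\{e\}$ and $\mathrm e^{-\kappa}=(\mu+\check\mu+\mu_0)/3$, where $\check\mu$ is the law of $g_1^{-1}$ and $\mu_0$ is a symmetric probability measure of full support.

In every case, (ii) survives if $U$ is made smaller.
\end{remark}

\subsection{Preview}

Section \ref{setting} introduces the information process and a smoothed version of it. Section \ref{theorems} states the results. Theorem \ref{mean} gives the existence of the asymptotic entropy, and follows by averaging from the trajectorial Theorems \ref{reversed} and \ref{shannon}, which are our main results. Consequences for boundaries and harmonic functions appear in Subsection \ref{consequences}, and the application to random matrices in Subsection \ref{ramifications}.

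The main theorems are proved in Section \ref{proofs}, and the application in Section \ref{flags}. Elementary estimates are collected in two appendices.

\section{The information process}\label{setting}

Let $\Pi_n$ be the conditional law of $X_n$ given $\F(0)$. In the random walk case, $\Pi_n=\mu^{*n}$. For a window $K$, the \textit{information process} is
\begin{equation}
I_n^K:=-\log\Pi_n(X_nK),\qquad n\geqslant0.
\end{equation}

It is sometimes convenient to replace windows by partitions. A \textit{grid} is a countable Borel partition $\mathcal C$ of $G$ whose cells satisfy $x_CN\subseteq C\subseteq x_CN^2$, for suitable centers $x_C$ and one compact symmetric neighborhood $N$ of $e$. Grids exist for every $N$: if the translates $x_iN$ form a maximal disjoint family, then the sets $x_iN^2$ cover $G$. Comparing volumes, we obtain for compact $S\subseteq G$ and all $x\in G$ that
\begin{equation}\label{count}
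\#\{C\in\mathcal C\colon C\cap xS\neq\varnothing\}\leqslant m(SN^3)/m(N).
\end{equation}
We write $[x]$ for the cell of $x$, and set $I_n^{\mathcal C}:=-\log\Pi_n([X_n])$.

Neither process is easy to follow from one time to the next, so we blur the position by an independent error. Smoothing of this kind is used on Lie groups by Kittle and Kogler \cite{KK}. We enlarge $\Omega$ by independent variables $(V_k)_{k\in\mathbb Z}$, independent of $\mathcal A$, each with density $\varphi:=\mathbf 1_U/m(U)$. We let $\theta$ shift these variables as well. The enlarged system is ergodic, being the product of an ergodic system and a mixing one.

Given $\F(0)$, the \textit{blurred position} $Y_n:=X_nV_n$ has the density
\begin{equation}
p_n(y)=\int_G\varphi(x^{-1}y)\,\Pi_n(\mathrm dx)=\frac{\Pi_n(yU)}{m(U)}.
\end{equation}
We define
\begin{equation}
J_n:=-\log\big(m(U)\,p_n(Y_n)\big),\qquad H_n:=\E[J_n].
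\end{equation}
Then $J_0=0$, and $0\leqslant J_n<\infty$ almost surely. The number $H_n$ is the conditional mutual information of $X_n$ and $Y_n$ given $\F(0)$. The next lemma, proved in Appendix \ref{appwindow}, shows that the three processes are interchangeable.

\begin{lemma}\label{window}
For every window $K$, and every grid $\mathcal C$ with associated neighborhood $N$, we have
\[
\sup_n\E\big[\exp|I_n^K-J_n|\big]<\infty,\qquad
\sup_n\E\big[\exp|I_n^{\mathcal C}-I_n^{N^4}|\big]<\infty.
\]
\end{lemma}

\section{The theorems}\label{theorems}

We begin with the statement about expectations.

\begin{theorem}\label{mean}
Under the Assumptions \ref{ass}, each $H_n$ is finite and the \textsf{asymptotic entropy}
\begin{equation}
h:=\lim_{n\to\infty}(H_{n+1}-H_n)\in[0,\infty)
\end{equation}
exists. Moreover, $\E[I_n^K]/n\to h$ for every window $K$. In particular, $h$ does not depend on $U$.
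\end{theorem}

To study an increment $J_{n+1}-J_n$ along a trajectory, we place its last step at time $1$ and let the starting time recede into the past. Thus we set
\begin{equation}
A_n:=Y_n\circ\theta^{-n}=g_{1-n}\cdots g_0\,V_0,\qquad
B_n:=Y_{n+1}\circ\theta^{-n}=g_{1-n}\cdots g_0\,g_1V_1.
\end{equation}
When $n$ increases by one, both points are multiplied \textit{on the left} by $g_{-n}$. Their relative position
\begin{equation}
D:=A_n^{-1}B_n=V_0^{-1}g_1V_1
\end{equation}
therefore does not depend on $n$. Since $g_{-n}$ is $\F(-n)$-measurable, the $\sigma$-algebras
\begin{equation}
\G(n):=\F(-n)\vee\sigma(A_n),\qquad \G'(n):=\F(-n)\vee\sigma(B_n)
\end{equation}
both \textit{decrease} with $n$. These two observations take the place of subadditivity.

\subsection{Main results}

\begin{theorem}\label{reversed}
Under the Assumptions \ref{ass}, the variable $D$ has a conditional density $k_n$ given $\G(n)$, and $D^{-1}$ has a conditional density $k_n'$ given $\G'(n)$. Almost surely,
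\begin{equation}\label{identity}
f_n:=(J_{n+1}-J_n)\circ\theta^{-n}=\log k_n'(D^{-1})-\log k_n(D).
\end{equation}
The sequence $(f_n)$ converges almost surely to a limit $f$, and $\E[\sup_n|f_n|]<\infty$.
\end{theorem}

\begin{theorem}\label{shannon}
Under the Assumptions \ref{ass}, we have for every window $K$ the \textsf{Shannon theorem}
\begin{equation}\label{smb}
\lim_{n\to\infty}-\tfrac1n\log\Pi_n(X_nK)=h\qquad\text{almost surely and in }L^1(\PP).
\end{equation}
More precisely, almost surely,
\begin{equation}\label{uniform}
\max_{0\leqslant a\leqslant b\leqslant n}\big|I_{b-a}^K\circ\theta^a-(b-a)\,h\big|=o(n).
\end{equation}
The same assertions hold with $J$, or with $I^{\mathcal C}$ for any grid $\mathcal C$, in place of $I^K$.
\end{theorem}

In particular, \eqref{problem} converges almost surely for \textit{every} probability measure with finite first moment on a compactly generated group $G$.

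\begin{remark}
The constant $h$ extends the classical entropy. For countable $G$, take $K=\{e\}$.

Next, consider a random walk with finite first moment, and suppose that $\mu$ has a bounded density. Let $q_n$ be the density of $\mu^{*n}$. The pair $(Y_n,X_{n+1})$ has a joint density bounded by a constant times $\min\{p_n(y),q_{n+1}(z)\}$. With $\kappa$ as in Remark \ref{first}, the expectations
\[
\E\Big[\mathrm e^{-\kappa(Y_n^{-1}X_{n+1})}\big(q_{n+1}(X_{n+1})/p_n(Y_n)\big)^{\pm1}\Big]
\]
are therefore bounded. Also $\kappa(Y_n^{-1}X_{n+1})=\kappa(V_n^{-1}g_{n+1})=o(n)$ almost surely. By the Borel--Cantelli lemma, $-\frac1n\log q_n(X_n)$ has the same limit $h$.\end{remark}

\subsection{Important consequences}\label{consequences}

\begin{proof}[Proof of Theorem \ref{mean} from Theorem \ref{reversed}]
We have $H_0=0$ and $H_{n+1}-H_n=\E[f_n]$. By dominated convergence this tends to $h=\E[f]$, which is non-negative because every $H_n$ is. Lemma \ref{window} shows that $\E[I_n^K]-H_n$ is bounded.
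\end{proof}

For the rest of this subsection we work in the random walk case, under the Assumptions \ref{ass}. We write $\mathrm I(\,\cdot\,;\,\cdot\,)$ for mutual information. Since $Y_{n+1}=g_1\,(Y_n\circ\theta)$ with independent factors, we have
\begin{equation}\label{firststep}
\mathrm I(g_1;Y_{n+1})=\E\bigg[\log\frac{p_n(g_1^{-1}Y_{n+1})}{p_{n+1}(Y_{n+1})}\bigg]=H_{n+1}-H_n\longrightarrow h.
\end{equation}

Let $\Xi$ be a Polish space with a Borel action of $G$. Let $\xi$ be a $\Xi$-valued measurable function of $(g_1,g_2,\ldots)$ with $\xi=g_1\cdot(\xi\circ\theta)$ almost surely. Its law $\nu$ has \textit{Furstenberg entropy} $h(\nu):=\mathrm I(g_1;\xi)$. Part (b) below adapts the counting criterion of Kaimanovich \cite{Kai00}.

\begin{corollary}[\textsf{Comparison with Furstenberg entropy}]\label{boundary}\
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\pi_n(Y_n)\to\xi$ in probability for some Borel maps $\pi_n\colon G\to\Xi$, then $h(\nu)\leqslant h$.
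\item Let $\Gamma_n\subseteq\Xi\times G$ be Borel sets with $\limsup_n\PP[(\xi,Y_n)\in\Gamma_n]>0$. Suppose that, for large $n$, every section $\{y\colon(\zeta,y)\in\Gamma_n\}$ has Haar measure at most $\mathrm e^{\beta n}$. Then $h\leqslant h(\nu)+\beta$.
\end{enumerate}
\end{corollary}

\begin{proof}
Mutual information decreases under measurable maps and is lower semicontinuous under convergence in law. Thus (a) follows from \eqref{firststep}.

For (b), we may assume $h(\nu)<\infty$. Then $(g_1,\xi)$ has a density $j$ with respect to $\mu\otimes\nu$, and $g\nu=j(g,\cdot)\,\nu$ for $\mu$-almost every $g$. Iterating, we see that $(g_1,\ldots,g_n,\xi)$ has the density
\[
\Lambda_n=\prod_{k=1}^n j(g_k,X_{k-1}^{-1}\xi)
\]
with respect to $\mu^{\otimes n}\otimes\nu$. Under $\PP$ we have $X_{k-1}^{-1}\xi=\xi\circ\theta^{k-1}$, so $\frac1n\log\Lambda_n\to h(\nu)$ by the ergodic theorem. For $\varepsilon>0$, consider the event
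\[
\big\{(\xi,Y_n)\in\Gamma_n,\quad \Lambda_n\leqslant \mathrm e^{n(h(\nu)+\varepsilon)},\quad p_n(Y_n)\leqslant \mathrm e^{-n(h-\varepsilon)}\big\}.
\]
By Theorem \ref{shannon}, its probability does not tend to zero. Passing to the product measure bounds this probability by $\exp\big(n(h(\nu)+\beta-h+2\varepsilon)\big)$. Now let $\varepsilon\downarrow0$.
\end{proof}

\begin{remark}\label{cat}
Suppose that $\E|g_1|<\infty$. Taking for $\Xi$ a point and for $\Gamma_n$ word balls, we obtain Guivarc'h's inequality \cite{Gui80} for singular laws:
\[
h\leqslant\lim_{n}\frac{\E|X_n|}{n}\cdot\limsup_k\frac{\log m(U^k)}{k}.
\]

Next, let $G$ be the isometry group of a proper CAT(0) space with base point $o$, and suppose that it acts cocompactly. Assume that the speed $\sigma=\lim_n d(o,X_no)/n$ is positive. Karlsson and Margulis \cite{KM99} show that almost surely there is a geodesic ray $\gamma$ from $o$ with $d(X_no,\gamma(\sigma n))=o(n)$. Let $\xi$ be its endpoint in the visual compactification $\Xi$. Then (a) applies with $\pi_n(y)=yo$, and (b) applies with every $\beta>0$. Hence $h=h(\nu)$. The support of $\mu$ need not generate a discrete subgroup.
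\end{remark}

A bounded function $F$ is \textit{$\mu$-harmonic} if $F(x)=\int F(xg)\dd\mu(g)$ for all $x$. We call it \textit{uniformly continuous} if $\sup_x|F(xv)-F(x)|\to0$ as $v\to e$. The following form of the entropy criterion of \cite{Der80,KV83,Der86} is proved in Subsection \ref{proofliouville}.

\begin{corollary}[\textsf{Entropy and harmonic functions}]\label{liouville}
Suppose that the support of $\mu$ generates a dense subgroup of $G$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $h=0$, every bounded, uniformly continuous $\mu$-harmonic function is constant.
\item If every bounded, continuous $\check\mu$-harmonic function is constant, then $h=\int\log\Delta\dd\mu$. In particular, $h=0$ in this case whenever $\mu$ is symmetric or $G$ is unimodular.
\end{enumerate}
\end{corollary}

\begin{remark}
Uniform continuity cannot be weakened to continuity in (a); compare \cite{JR07}. Give the lamplighter group $\{0,1\}^{\mathbb Z^3}\rtimes\mathbb Z^3$ the product topology, and let $\mu$ be uniform on the six unit moves and the switch of the current lamp. The group has polynomial growth, so $h=0$ by Remark \ref{cat}. Yet the probability that the lamp at the origin is eventually lit is a continuous harmonic function, and it is non-constant by transience. We do not know whether the converse of (a) holds.
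\end{remark}

\subsection{Ramifications}\label{ramifications}

The freedom to use dependent steps, and the uniformity in \eqref{uniform}, are useful even for independent random matrices.

Let $G=\mathrm{GL}_d(\R)$. Assume condition (i) of Assumptions \ref{ass}, and $\E[\log^+\|g_1^{\pm1}\|]<\infty$. The theorem of Oseledets \cite{Ose68} provides exponents $\chi_1>\cdots>\chi_s$ and a measurable splitting $\R^d=E_1\oplus\cdots\oplus E_s$, with constant dimensions $d_i$ and $E_i=g_1\,(E_i\circ\theta)$. Almost surely,
\begin{equation}\label{oseledets}
\tfrac1n\log|X_n^{-1}v|\to-\chi_i,\qquad \tfrac1n\log|g_{1-n}\cdots g_0\,v|\to\chi_i,
\end{equation}
uniformly over unit vectors $v\in E_i$. Moreover, the angle between $E_i\circ\theta^n$ and the sum of the other spaces at $\theta^n\omega$ is $\mathrm e^{o(n)}$.

By \eqref{oseledets}, the \textit{Oseledets flag} $\xi:=(E_1\oplus\cdots\oplus E_i)_{i\leqslant s}$ is a function of $(g_1,g_2,\ldots)$. We equip the manifold of flags of this type with a Riemannian metric. A measure $\nu$ on it is \textit{exact dimensional} with dimension $\delta$ if $\log\nu(B(\zeta,\varepsilon))/\log\varepsilon\to\delta$ as $\varepsilon\downarrow0$, for $\nu$-almost every $\zeta$.

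\begin{theorem}\label{dimension}
In this setting, the conditional law of $\xi$ given $\F(0)$ is almost surely exact dimensional, with
\begin{equation}\label{ly}
\delta=\sum_{q=1}^r\frac{h_q-h_{q-1}}{\lambda_q}.
\end{equation}
Here $\lambda_1<\cdots<\lambda_r$ are the distinct positive differences $\chi_j-\chi_i$, we set $h_0=0$, and $h_1,\ldots,h_r$ are the asymptotic entropies specified in Section \ref{flags}.

In particular, for every probability measure $\mu$ on $\mathrm{GL}_d(\R)$ with $\int\log^+\|g^{\pm1}\|\dd\mu(g)<\infty$, the law of the Oseledets flag of the random walk is exact dimensional.
\end{theorem}

If the support of $\mu$ generates a Zariski dense subgroup of $\mathrm{SL}_d(\R)$, this law is the unique stationary measure on complete flags \cite{GR85,GM89}. Ledrappier and Lessa \cite{LL23} proved its exact dimensionality for \textit{discrete} $\mu$. Theorem \ref{dimension} needs neither discreteness nor independence. It does not treat the projections of this measure to smaller flag manifolds, which are covered for discrete laws in \cite{Rap21,LL23}.

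\section{Details and proofs}\label{proofs}

\subsection{A backwards martingale}

We use the fact that a likelihood ratio becomes a martingale under the reference measure when time is reversed, as in the trajectorial treatment of relative entropy in \cite{FJ16,KST20}. The maximal estimate below is a version of Chung's \cite{Chu61}.

\begin{lemma}\label{martingale}
Let $D$ be a $G$-valued random variable with $\E[\kappa(D)]<\infty$, and let $(\G(n))_{n\geqslant0}$ be decreasing $\sigma$-algebras. Suppose that $D$ has a conditional density $k_n\leqslant c$ given $\G(n)$, for every $n$ and a fixed constant $c$. Then $\log k_n(D)$ converges almost surely, and $\E[\sup_n|\log k_n(D)|]<\infty$.
\end{lemma}

\begin{proof}
Let $w$ be the probability density proportional to $\mathrm e^{-\kappa}$. On $\Omega\times G$, let $\mathbb Q:=\PP\otimes(w\,m)$, and let $\widetilde\PP$ be the law of $\omega\mapsto(\omega,D(\omega))$. On the decreasing $\sigma$-algebras $\mathcal H(n):=\G(n)\otimes\mathcal B(G)$, the likelihood ratios are
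\[
\ell_n(\omega,x):=\frac{k_n(\omega,x)}{w(x)}=\frac{\mathrm d\widetilde\PP}{\mathrm d\mathbb Q}\bigg|_{\mathcal H(n)}(\omega,x).
\]
Thus $(\ell_n)$ is a backwards $\mathbb Q$-martingale, and converges $\mathbb Q$-almost surely. It also converges $\widetilde\PP$-almost surely, because $\widetilde\PP\ll\mathbb Q$ on $\mathcal H(0)$.

Fix $t>0$ and $M\in\mathbb N$. Let $S_n$ be the event that $n$ is the largest index in $\{0,\ldots,M\}$ with $\ell_n<\mathrm e^{-t}$. These events are disjoint and $S_n\in\mathcal H(n)$. Therefore
\[
\widetilde\PP\Big[\min_{n\leqslant M}\ell_n<\mathrm e^{-t}\Big]=\sum_{n=0}^M\int_{S_n}\ell_n\dd\mathbb Q\leqslant \mathrm e^{-t}.
\]
Letting $M\to\infty$ and integrating in $t$, we find that $L:=\sup_n(\log\ell_n(D))^-$ has expectation at most $1$. Both assertions now follow from
\[
\log w(D)-L\leqslant\log k_n(D)\leqslant\log c.\qedhere
\]
\end{proof}

\subsection{The proof of Theorem \ref{reversed}}

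Let $\Sigma_n$ be the conditional law of the pair $(g_{1-n}\cdots g_0,\ g_{1-n}\cdots g_1)$ given $\F(-n)$. The variables $V_0,V_1$ are independent of each other and of $\mathcal A$. Hence, given $\F(-n)$, the pair $(A_n,B_n)$ has the density
\[
r_n(y,z)=\int\varphi(x^{-1}y)\,\varphi(\tilde x^{-1}z)\,\Sigma_n(\mathrm dx,\mathrm d\tilde x)
\]
with respect to $m\otimes m$. Its marginals are $a_n=p_n\circ\theta^{-n}$ and $b_n=p_{n+1}\circ\theta^{-n}$, where the shift acts on the suppressed argument $\omega$. Since $\varphi\leqslant1/m(U)$, we have
\begin{equation}\label{jointbound}
r_n(y,z)\leqslant\min\{a_n(y),b_n(z)\}/m(U).
\end{equation}

By the left invariance of $m$, the required conditional densities are
\[
k_n(x)=\frac{r_n(A_n,A_nx)}{a_n(A_n)},\qquad k_n'(x)=\frac{r_n(B_nx,B_n)}{b_n(B_n)}.
\]
Evaluated at $D$ and $D^{-1}$, respectively, they have the same numerator $r_n(A_n,B_n)$, which is almost surely positive. Consequently
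\[
\log k_n'(D^{-1})-\log k_n(D)=\log a_n(A_n)-\log b_n(B_n)=(J_{n+1}-J_n)\circ\theta^{-n}.
\]
This is \eqref{identity}.

By \eqref{jointbound}, both $k_n$ and $k_n'$ are bounded by $1/m(U)$. By \eqref{moment}, the variable $\kappa(D)=\kappa(D^{-1})$ is integrable. Applying Lemma \ref{martingale} once to $D$ and $(\G(n))$, and once to $D^{-1}$ and $(\G'(n))$, completes the proof.\qed

\subsection{The proof of Theorem \ref{shannon}}

\step{1} We treat $J$ first, by a uniform version of Breiman's argument \cite{Bre57}. From \eqref{identity} and $J_0=0$ we obtain
\[
J_{b-a}\circ\theta^a=\sum_{k=a}^{b-1}f_{k-a}\circ\theta^k.
\]
Set $\rho_M:=\sup_{j\geqslant M}|f_j-f|$. By Theorem \ref{reversed}, $\rho_0$ is integrable and $\E[\rho_M]\to0$. For $0\leqslant a\leqslant b\leqslant n$, we have
\[
\big|J_{b-a}\circ\theta^a-(b-a)h\big|\leqslant
M\max_{k<n}\rho_0\circ\theta^k+\sum_{k<n}\rho_M\circ\theta^k
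+2\max_{l\leqslant n}\Big|\sum_{k<l}(f\circ\theta^k-h)\Big|,
\]
where all indices are non-negative. Recall that $h=\E[f]$. By the ergodic theorem, the right-hand side is almost surely $n\,\E[\rho_M]+o(n)$. Letting $M\to\infty$ proves \eqref{uniform} for $J$. Convergence of $J_n/n$ in $L^1$ follows from $\E|f_k-f|\to0$ and the mean ergodic theorem.

\step{2} Lemma \ref{window} and stationarity give a constant $c$ such that
\[
\PP\big[\,|I_{b-a}^K-J_{b-a}|\circ\theta^a>3\log(b+1)\big]\leqslant c\,(b+1)^{-3}.
\]
This is summable over $0\leqslant a\leqslant b<\infty$, so the Borel--Cantelli lemma transfers \eqref{uniform} to $I^K$. Convergence in $L^1$ transfers as well, since $\E|I_n^K-J_n|$ is bounded. The same argument leads from $I^{N^4}$ to $I^{\mathcal C}$.\qed

\subsection{The proof of Corollary \ref{liouville}}\label{proofliouville}

\step{1} We prove (a). Let $F$ be bounded, harmonic and uniformly continuous, and fix $\varepsilon>0$. Shrink $U$ so that $|F(xv)-F(x)|\leqslant\varepsilon$ for all $x\in G$ and $v\in U$. This does not change $h$. Harmonicity gives $F(xg)=\E[F(xgX_n)]$ and $F(x)=\E[F(xX_{n+1})]$, so
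\[
|F(xg)-F(x)|\leqslant2\varepsilon+\|F\|_\infty\,\|p_n(g^{-1}\,\cdot\,)-p_{n+1}\|_1.
\]
By Pinsker's inequality, the $\mu$-integral of the last norm is at most $\sqrt{2\,\mathrm I(g_1;Y_{n+1})}$. This tends to zero by \eqref{firststep}. As $\varepsilon$ was arbitrary, $\int|F(xg)-F(x)|\dd\mu(g)=0$ for every $x$. By continuity, $F$ is invariant under right multiplication by the support of $\mu$, and is therefore constant.

\step{2} For (b), we first pass to the lazy law $\mu':=(\delta_e+\mu)/2$. It satisfies \eqref{moment} once $\kappa$ is set equal to zero on $U^2$. The density $\mu'^{*n}*\varphi$ is the mixture of $p_0,\ldots,p_n$ with weights $c_{n,k}=2^{-n}\binom nk$. The usual bounds for the entropy of a mixture give, with the obvious notation,
\[
\sum_kc_{n,k}H_k\leqslant H_n'\leqslant\sum_kc_{n,k}H_k+\log(n+1).
\]
Hence $h'=h/2$, and it suffices to prove $h'=\int\log\Delta\dd\mu'$.

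\step{3} We claim that
\begin{equation}\label{merging}
\|\mu'^{*n}*\psi\|_1\longrightarrow0\qquad\text{for all }\psi\in L^1(m)\text{ with }\textstyle\int\psi\dd m=0.
\end{equation}
For $\psi=\psi_0-\mu*\psi_0$, this follows from $\sum_k|c_{n,k}-c_{n,k-1}|\to0$. By the Hahn--Banach theorem, it remains to show that any $F\in L^\infty(m)$ annihilating all such functions is constant.

Such an $F$ satisfies $F(y)=\int F(gy)\dd\mu(g)$ almost everywhere. For $\chi\in C_c(G)$, the function $y\mapsto\int F(y^{-1}z)\chi(z)\dd m(z)$ is then bounded, continuous and $\check\mu$-harmonic, hence constant. Thus every left translate of $F$ equals $F$ almost everywhere. By Fubini's theorem, $F$ is almost everywhere constant.

\step{4} We now apply Theorem \ref{reversed} to $\mu'$. Let $k$ and $k'$ be the unconditional densities of $D$ and $D^{-1}$, and let $\varphi_x$ be the conditional density of $V_0$ given $D=x$. The pair $(A_n,D)$ is independent of $\F(-n)$, and has the density $(y,x)\mapsto k(x)\,(\mu'^{*n}*\varphi_x)(y)$. By \eqref{merging} and dominated convergence,
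\[
\E\Big|1-\frac{k(D)}{k_n(D)}\Big|\leqslant\int_Gk(x)\,\|\mu'^{*n}*(\varphi_x-\varphi)\|_1\dd m(x)\longrightarrow0.
\]
The same argument with $g_1V_1$ in place of $V_0$ shows that $k_n'(D^{-1})\to k'(D^{-1})$ in probability. Finally, $k'(x^{-1})=k(x)\Delta(x)$ almost everywhere. Therefore
\[
f=\log\Delta(D)=\log\Delta(g_1)+\log\Delta(V_1)-\log\Delta(V_0).
\]
Since $f$ is integrable, so is $\log\Delta(g_1)$, and taking expectations gives the result.\qed

\section{The dimension of the Oseledets flag}\label{flags}

This section proves Theorem \ref{dimension}. Splitting a ball according to the contraction rates goes back to Ledrappier and Young \cite{LY85}. Coordinates adapted to the flag of the past are used in \cite{LL23}, and \eqref{tracking} below is Kaimanovich's geometric form of the Oseledets theorem \cite{Kai89}. All the entropy estimates will come from Theorem \ref{shannon}. We assume $s\geqslant2$, since otherwise the flag manifold is a point.

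For a countably valued random variable $Z$ and a $\sigma$-algebra $\G$, we write $\iota(Z\,|\,\G)$ for the value of $-\log\PP[Z=z\,|\,\G]$ at $z=Z$. We use the rules (R1)--(R3) of Appendix \ref{apprules}. Every $o(\cdot)$ in this section is meant almost surely.

\step{1} \textit{Triangular form.} By \eqref{oseledets}, the spaces $E_i\oplus\cdots\oplus E_s$ are $\F(0)$-measurable. Write $\R^d=\R^{d_1}\oplus\cdots\oplus\R^{d_s}$, and choose an $\F(0)$-measurable orthogonal matrix $O$ that maps each $\R^{d_i}\oplus\cdots\oplus\R^{d_s}$ onto $E_i\oplus\cdots\oplus E_s$. Replace $g_k$ by $(O\circ\theta^{k-1})^{-1}g_k\,(O\circ\theta^k)$, and $\xi$ by $O^{-1}\xi$. This preserves condition (i), the norms of the steps, and the dimension in question. We may thus assume that all steps lie in the group $T$ of invertible block lower triangular matrices.

Let $T_0\subseteq T$ be the subgroup with identity diagonal blocks. Let $\alpha$ be the diagonal matrix that acts on $\R^{d_i}$ as $\mathrm e^{\chi_i}$. For $i>j$, we call $\chi_j-\chi_i$ the \textit{rate} of the block $(i,j)$, since
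\begin{equation}\label{rates}
(\alpha^{-n}v\alpha^n)_{ij}=\mathrm e^{n(\chi_j-\chi_i)}\,v_{ij},\qquad v\in T_0.
\end{equation}
The group $T$ is compactly generated, and its word length satisfies
\begin{equation}\label{length}
|g|\leqslant c\,\big(1+\log^+\|g\|+\log^+\|g^{-1}\|\big).
\end{equation}
For block diagonal matrices this follows from the singular value decomposition. For $v\in T_0$ it follows from \eqref{rates}, because $\alpha^nv\alpha^{-n}$ lies in a fixed compact set for some $n=O(1+\log\|v\|)$. A general $g$ is the product of its block diagonal part and an element of $T_0$ of norm at most $\|g\|\,\|g^{-1}\|$.

\step{2} \textit{Tracking.} There is a unique $u\in T_0$ with $u\,\R^{d_i}=E_i$ for all $i$. The estimate on angles gives $\log\|u^{\pm1}\circ\theta^n\|=o(n)$. The matrix $\alpha_n:=u^{-1}X_n\,(u\circ\theta^n)$ is block diagonal. By \eqref{oseledets}, all singular values of its $i$-th block are $\mathrm e^{n\chi_i+o(n)}$. Since $X_n^{-1}u\alpha^n=(u\circ\theta^n)\,\alpha_n^{-1}\alpha^n$, we conclude from \eqref{length} that
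\begin{equation}\label{tracking}
|X_n^{-1}u\alpha^n|=o(n).
\end{equation}

\step{3} \textit{The quotient groups.} For $1\leqslant q\leqslant r$, let $T_q$ consist of those $v\in T_0$ whose blocks of rate at most $\lambda_q$ vanish. The matrices $v-\mathrm{Id}$ with $v\in T_q$ form an ideal in the algebra of block lower triangular matrices. Hence $T_q$ is a closed normal subgroup of $T$, and the coset of an element of $T_0$ is parametrized by its blocks of rate at most $\lambda_q$.

By \eqref{length} and Remark \ref{first}, the steps projected to $T/T_q$ satisfy the Assumptions \ref{ass}. We define $h_q$ as their asymptotic entropy. Fix a grid on $T/T_q$, write $[g]_q$ for the cell of $gT_q$, and set
\[
W_q(n):=[u\alpha^n]_q.
\]
Let $t\to\infty$ through the integers, and let $0\leqslant a\leqslant b=O(t)$ be deterministic integers depending on $t$. We claim that
\begin{equation}\label{increment}
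\iota\big(W_q(b)\,\big|\,\F(a)\big)=(b-a)\,h_q+o(t).
\end{equation}

Indeed, \eqref{uniform} gives this formula with $[X_a^{-1}X_b]_q$ in place of $W_q(b)$. By \eqref{count}, a word ball of radius $\varepsilon t$ meets at most $\mathrm e^{c(\varepsilon t+1)}$ cells. Now $X_a$ is $\F(a)$-measurable. Hence \eqref{tracking} shows that, given $\F(a)$, each of the two cells confines the other to a list of that size for all large $t$. Rules (R1) and (R3) yield \eqref{increment}.

\step{4} \textit{Adding up the scales.} Set $n_q:=\lfloor t/\lambda_q\rfloor$, $n_{r+1}:=0$, and $Z_q:=W_q(n_q)$. With $\mathcal Z_q:=\F(0)\vee\sigma(Z_{q+1},\ldots,Z_r)$, we shall prove
\begin{equation}\label{layer}
\iota(Z_q\,|\,\mathcal Z_q)=(n_q-n_{q+1})\,h_q+o(t).
\end{equation}
For $q=r$ this is \eqref{increment}. Let $q<r$, and abbreviate $a:=n_{q+1}$ and $W:=W_q(a)$.

We begin with the upper bound. The value of $Z_{q+1}$ confines $W$ to a list of bounded size, by projection from $T/T_{q+1}$ to $T/T_q$. So does the value of $Z_q$. To see this, suppose that $u',u''\in T_0$ give the same value of $Z_q$, and put $v=u'^{-1}u''$. Then $\alpha^{-n_q}v\alpha^{n_q}$ lies in a fixed compact set modulo $T_q$. By \eqref{rates} and $a\leqslant n_q$, the same is true of $\alpha^{-a}v\alpha^a$. Rules (R1)--(R3) and \eqref{increment} now give
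\begin{align*}
\iota(Z_q\,|\,\mathcal Z_q)
&\leqslant\iota(W\,|\,\mathcal Z_q)+\iota\big(Z_q\,\big|\,\mathcal Z_q\vee\sigma(W)\big)\\
&\leqslant\iota\big(Z_q\,\big|\,\F(0)\vee\sigma(W)\big)+o(t)\\
&=\iota(Z_q\,|\,\F(0))-\iota(W\,|\,\F(0))+o(t)=(n_q-a)\,h_q+o(t).
\end{align*}

For the lower bound, put $Z':=(Z_{q+1},\ldots,Z_r)$. The matrices $X_{n_{q+1}},\ldots,X_{n_r}$ are $\F(a)$-measurable. Thus \eqref{tracking} and (R3) imply $\iota(Z'\,|\,\F(a))=o(t)$. Therefore
\begin{align*}
\iota(Z_q\,|\,\mathcal Z_q)
&\geqslant\iota\big(Z_q\,\big|\,\F(a)\vee\sigma(Z')\big)-o(t)\\
&\geqslant\iota(Z_q\,|\,\F(a))-\iota(Z'\,|\,\F(a))-o(t)=(n_q-a)\,h_q-o(t).
\end{align*}

This proves \eqref{layer}. Summing over $q$ by (R1), and then summing by parts, we obtain
\begin{equation}\label{atoms}
\iota\big((Z_1,\ldots,Z_r)\,\big|\,\F(0)\big)=\delta\,t+o(t),
\end{equation}
with $\delta$ as in \eqref{ly}.

\step{5} \textit{From atoms to balls.} The tuple $(Z_1,\ldots,Z_r)$ is a deterministic function of $u$, and so defines a partition $\mathcal P_t$ of $T_0$. Suppose that $v$ and $v'$ lie in the same atom. Applying \eqref{rates} with $n=n_q$ to the blocks of rate $\lambda_q$, for each $q$, we find $\|v^{-1}v'-\mathrm{Id}\|\leqslant c\,\mathrm e^{-t}$ for a constant $c$. Thus the atom $\mathcal P_t(v)$ of $v$ is contained in
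\[
B_t(v):=\{v'\in T_0\colon\|v^{-1}v'-\mathrm{Id}\|\leqslant c\,\mathrm e^{-t}\}.
\]

Conversely, let $v'\in B_t(v)$. By \eqref{rates}, for every $q$ the centers of $[v\alpha^{n_q}]_q$ and $[v'\alpha^{n_q}]_q$ are within a fixed word distance of each other. Call two atoms neighbors if their cells are related in this way. This relation is symmetric, and by \eqref{count} each atom has at most $c'$ neighbors, where $c'$ does not depend on $t$. If $\nu_\omega$ denotes the conditional law of $u$ given $\F(0)$, it follows that
\[
\int\frac{\nu_\omega(B_t(v))}{\nu_\omega(\mathcal P_t(v))}\dd\nu_\omega(v)
\leqslant\sum_{C\in\mathcal P_t}\ \sum_{C'\text{ a neighbor of }C}\nu_\omega(C')\leqslant c'.
\]
The integrand is at least $1$. The Borel--Cantelli lemma and \eqref{atoms} therefore give $-\log\nu_\omega(B_t(u))=\delta t+o(t)$.

Finally, the map that sends $v\in T_0$ to the flag $\big(v\,(\R^{d_1}\oplus\cdots\oplus\R^{d_i})\big)_{i\leqslant s}$ is a diffeomorphism onto an open subset of the flag manifold, and it sends $u$ to $\xi$. For fixed $u$ and large $t$, the image of $B_t(u)$ lies between two balls about $\xi$ whose radii are comparable to $\mathrm e^{-t}$. The local dimension at $\xi$ is thus almost surely $\delta$. Conditioning on $\F(0)$ completes the proof of Theorem \ref{dimension}.\qed

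\appendix

\section{The proof of Lemma \ref{window}}\label{appwindow}

We condition on $\F(0)$, and write $X$ for a variable with law $\Pi=\Pi_n$. Let $N$ be a compact symmetric neighborhood of $e$, let $V_N$ be independent and uniform on $N$, and let $S$ be compact. Then $Y=XV_N$ has density $\Pi(yN)/m(N)$, and $XS\subseteq YNS$. Hence
\begin{equation}\label{cover}
\E\bigg[\frac{\Pi(XS)}{\Pi(XV_NN)}\bigg]\leqslant\frac1{m(N)}\int_G\Pi(yNS)\dd m(y)=\frac{m\big((NS)^{-1}\big)}{m(N)}.
\end{equation}
The choice $N=U$, $S=\overline K$ bounds $\E[\exp(J_n-I_n^K)]$. Next, choose $N$ with $N^2\subseteq K$, and $S=U^2$. Since $XV_nU\subseteq XS$ and $XV_NN\subseteq XK$, the estimate \eqref{cover} also bounds $\E[\exp(I_n^K-J_n)]$.

For a grid with neighborhood $N$, we have $[x]\subseteq xN^4\subseteq x_CN^6$ whenever $x\in C$. Therefore $I_n^{\mathcal C}\geqslant I_n^{N^4}$, and
\[
\E\bigg[\frac{\Pi(XN^4)}{\Pi([X])}\bigg]\leqslant\sum_{C\in\mathcal C}\Pi(x_CN^6)
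\leqslant\sup_z\#\{C\colon x_C\in zN^6\}\leqslant\frac{m(N^9)}{m(N)}
\]
by \eqref{count}.\qed

\section{Three rules for conditional information}\label{apprules}

The last two rules below are instances of the likelihood ratio argument of Algoet and Cover \cite{AC88}.

\begin{lemma}
The following hold almost surely for countably valued random variables, with $t\in\mathbb N$.
\begin{enumerate}[label=\textnormal{(R\arabic*)}]
\item $\iota\big((Z,Z')\,|\,\G\big)=\iota(Z'\,|\,\G)+\iota\big(Z\,|\,\G\vee\sigma(Z')\big)$, and all three terms are non-negative.
\item If $\G_t\subseteq\G_t'$, then $\iota(Z_t\,|\,\G_t')\leqslant\iota(Z_t\,|\,\G_t)+o(t)$.
\item Suppose that for every $\varepsilon>0$ there are $\G_t$-measurable lists $\mathcal L_t$, of size at most $\mathrm e^{\varepsilon t}$ for large $t$, such that almost surely $Z_t\in\mathcal L_t$ eventually. Then $\iota(Z_t\,|\,\G_t)=o(t)$.
\end{enumerate}
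\end{lemma}

\begin{proof}
Rule (R1) is the product formula for conditional probabilities. For the other two, condition on $\G_t'$ and $\G_t$, respectively, and sum over the values of $Z_t$. This gives
\[
\E\big[\exp\big(\iota(Z_t\,|\,\G_t')-\iota(Z_t\,|\,\G_t)\big)\big]\leqslant1,\qquad
\E\big[\mathbf 1_{\{Z_t\in\mathcal L_t\}}\exp\iota(Z_t\,|\,\G_t)\big]\leqslant \mathrm e^{\varepsilon t}.
\]
By Markov's inequality and the Borel--Cantelli lemma, each integrand exceeds $t^2$ times its bound only finitely often.
\end{proof}

\end{document}
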